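# Bounded nodal lines and box crossings for planar Gaussian fields with sign-changing covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all nodal lines of a smooth stationary centred planar Gaussian field are bounded whenever its covariance is summable and has nonzero integral. No positivity, symmetry or smallness assumption is made. This proves the conjecture of Muirhead, Rivera and Vanneuville for these fields. The theorem also covers some long-range fields, including the band-limited field with covariance $2J_1(|x|)/|x|$, but not the random plane wave. Under square symmetry we also prove Russo–Seymour–Welsh estimates. The proof of boundedness combines an FKG-free blocking argument, similar to that of Klausen and Kravitz, with a new inequality $\mathbb P(\bigcap A_i)\ge\prod\mathbb P(A_i)^p$ for increasing events.

## 1. Introduction

Throughout, $f$ is a continuous centred stationary Gaussian field on $\mathbb R^2$, with covariance
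$$\kappa(x)=\mathbb E[f(0)f(x)]=\int e^{i\xi\cdot x}\,d\rho(\xi).$$
Its *nodal lines* are the components of $\{f=0\}$. It is *$D_4$-symmetric* if its law is invariant under the symmetries of the square. We write $B_r$ for the closed disc of radius $r$ about $0$.

Since $f$ and $-f$ have the same law, the sign of $f$ is expected to behave like critical percolation. Two basic predictions are:

- **(H)** As in Harris's theorem, $\{f\ge0\}$ has no unbounded component, so all nodal lines are bounded.
- **(RSW)** Rectangles of a fixed shape are crossed with probability bounded below, uniformly in the scale.

Muirhead, Rivera and Vanneuville [MRV, §1.5.1] call (H) "the most fundamental question still to be answered for planar Gaussian percolation". They conjecture it for all smooth non-degenerate $D_4$-symmetric fields with $\kappa(x)\to0$.

### 1.1 Previous results

When $\kappa\ge0$, the FKG inequality holds by Pitt's theorem [P]. In this case Alexander [A] proved (H). Beffara and Gayet [BG1] proved (RSW) under fast decay of $\kappa$. The decay assumption was weakened in [RV, MV] and removed, for crossings by $\{f>0\}$, by Köhler-Schindler and Tassion [KT].

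Much less was known when $\kappa$ changes sign.

- Level lines at every level *other than zero* are bounded, under $D_4$-symmetry [MRV].
- There is *at most one* unbounded nodal line if the spectral density is bounded below near the origin (Severo [S]; see also [A]).
- (H) holds for additive fields $g_1(x_1)+g_2(x_2)$ (Muirhead [M]). Their covariance does not tend to zero.
- (RSW) holds for ensembles whose negative correlations vanish asymptotically [BMW], and for lattice Markov models close to a product measure [BG2]. The latter paper lists smooth Gaussian fields as an open direction. It also reports crossing bounds of Vanneuville without FKG, under decay conditions that depend on the shape of the rectangle.

To my knowledge, (H) was not known for any field whose covariance changes sign and tends to zero, even with finite range.

### 1.2 New results

Let $Q_z=z+[0,1)^2$. Call a measurable function $g$ *summable* if $\sum_{z\in\mathbb Z^2}\sup_{Q_z}|g|<\infty$. Call a continuous real function *tame* if it is summable or is the Fourier transform of a summable function. Our hypotheses are the following.

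- **(A)** Near the origin, $\rho$ has a density bounded below by a positive constant.
- **(B)** There is a tame function $k$ with $\kappa\ge k$ pointwise.
- **(B′)** The covariance $\kappa$ is itself tame. This implies (B).

**Theorem 1 (bounded nodal lines).** *Let $f$ be ergodic, with $\kappa\in C^8$, and assume (A) and (B). Then almost surely all components of $\{f\ge0\}$, of $\{f\le0\}$ and of $\{f=0\}$ are bounded.*

No symmetry is assumed. Ergodicity is automatic if $\kappa(x)\to0$.

**Theorem 2 (box crossings).** *Let $f$ be $D_4$-symmetric, assume (A) and (B), and let $a>0$.*

*(i) There is $c>0$ such that, for every $n>0$, the probability that $\{f>0\}$ contains a left–right crossing of $[0,an]\times[0,n]$ lies in $[c,1-c]$.*

*If (B′) holds, then also:*

*(ii) There is $c>0$ such that, for all large $n$, with probability at least $c$ a component of $\{f=0\}\cap([0,an]\times[0,n])$ joins the left and right sides.*

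*(iii) There are $C,\alpha>0$ such that, for $1\le r\le R$, a component of $\{f\ge0\}$ meets both $B_r$ and $\mathbb R^2\setminus B_R$ with probability at most $C(r/R)^\alpha$.*

An *increasing event on* a compact set $D$ means an event $\{f|_D\in A\}$, where $A\subset C(D)$ is open or closed, and $v\ge u\in A$ implies $v\in A$. Decreasing events are defined similarly. For any fixed family of paths in $D$, the event that $f>0$ along some path of the family is open and increasing.

**Theorem 3 (FKG up to a power).** *Assume (A) and (B). There is $p\ge1$, depending only on $\kappa$, such that for every $m$ and all increasing events $A_1,\dots,A_m$,*
$$\mathbb P\Big(\bigcap_{i=1}^m A_i\Big)\ge\prod_{i=1}^m\mathbb P(A_i)^p .$$

**Examples.**

1. If $|\kappa(x)|\le C|x|^{-2-\varepsilon}$ and $\int\kappa\ne0$, then (A) and (B′) hold. Indeed, $\rho$ has a continuous density, equal to $(2\pi)^{-2}\int\kappa$ at $0$. This includes white noise convolved with any Schwartz function of nonzero integral.
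2. If $\rho$ is uniform on the unit disc, then (A) and (B′) hold. This is the full-band field of [SW]. Its covariance $2J_1(|x|)/|x|$ changes sign infinitely often and is not integrable.
3. If $\kappa$ is negative only on a bounded set, then (B) holds with $k=\min(\kappa,0)$, however slowly $\kappa$ decays.

**What is not proved.** The conjecture of [MRV] is not settled in full. In particular, (A) excludes summable covariances with $\int\kappa=0$, and the random plane wave $\kappa(x)=J_0(|x|)$. For the latter, the conclusion of Theorem 3 is false. The mean of $f$ over $\partial B_r$ equals $J_0(r)f(0)$, so choosing $J_0(r)<0$ gives two disjoint increasing events of probability $1/2$.

### 1.3 The ideas and their sources

Klausen and Kravitz [KK] prove half-plane non-coexistence for lattice percolation without FKG. Recurrence along the boundary line gives points of the infinite cluster on both sides of the origin. Uniqueness joins them by an arch, and the arch blocks the dual. Self-duality then turns non-coexistence into non-percolation.

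Our argument is similar, but takes place in the plane with a disc removed. It also produces an arch with no correlation inequality. There is now no boundary to close the arch, so a second arch is needed on the other side of the disc. We obtain it by symmetry, as in Gandolfi, Keane and Russo [GKR]. Only two events have to be combined, so the loss of a power in Theorem 3 is harmless.

Theorem 3 is related to reverse hypercontractivity [Bo] and to the Gaussian reverse Hölder inequalities of Chen, Dafnis and Paouris [CDP], which assume a matrix inequality. The new observation is that for monotone events this inequality is needed only on positive measures, where it follows from (A) and (B). Bollobás and Riordan [BR2] used an inequality of the same shape for products of finite posets.

For Theorem 2 we adapt the cascade of [KT]. We also use an idea from [BR1]: if long crossings are unlikely, then paths have nearly square bounding boxes.

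We use two standard facts of plane topology (see [N]).

- **(T1)** If a closed subset of the plane separates two points, then one of its components does.
- **(T2)** In a rectangle, every left–right crossing meets every top–bottom crossing. A compact subset that meets every left–right crossing has a component joining top and bottom. The same holds with the directions exchanged.

## 2. Correlation inequalities

The measures $\mu,\nu,\sigma$ in this section are finitely supported. Write
$$k[\mu,\nu]=\iint k(x-y)\,d\mu(x)\,d\nu(y),\qquad \|\sigma\|^2=\kappa[\sigma,\sigma]=\operatorname{Var}\int f\,d\sigma .$$
Set $\hat\sigma(\xi)=\int e^{i\xi\cdot x}d\sigma(x)$. For positive $\mu$, set $|\mu|_2^2=\sum_z\mu(Q_z)^2$.

**Lemma 4.** *For $1\le i\le m$, let $A_i$ be an event on a compact set $D_i$ that is either increasing ($s_i=1$) or decreasing ($s_i=-1$). Let $D_i^+$ be the $1$-neighbourhood of $D_i$, and let $p>0$. Suppose that*
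$$\sum_i\|\mu_i\|^2\le p\,\Big\|\sum_i s_i\mu_i\Big\|^2\tag{1}$$
*for all positive measures $\mu_i$ on $D_i^+$. Then $\mathbb P(\bigcap A_i)\ge\prod\mathbb P(A_i)^p$. If instead the reverse of (1) holds for all such measures, then $\mathbb P(\bigcap A_i)\le\prod\mathbb P(A_i)^p$.*

*Proof.* We first treat smooth functions of $X=(f(x_1),\dots,f(x_d))$. Identify vectors in $\mathbb R^d$ with signed measures on $\{x_1,\dots,x_d\}$. Let $F_i:\mathbb R^d\to[\varepsilon,2]$ be smooth with bounded derivatives, where $\varepsilon>0$. Suppose that $s_i\nabla F_i$ is everywhere a positive measure on $D_i^+$.

Let $(W_t)_{0\le t\le1}$ be a Brownian motion in $\mathbb R^d$, possibly degenerate, with $W_1$ distributed as $X$. Put
$$u_i(t,w)=\mathbb E F_i(w+W_{1-t}),\qquad M_i(t)=u_i(t,W_t),\qquad \alpha_i(t)=\nabla\log u_i(t,W_t).$$
Then $M_i$ is a martingale and $dM_i=M_i\,\alpha_i\cdot dW$. The vector $\alpha_i$ is bounded, and $s_i\alpha_i$ is a positive measure on $D_i^+$. For $Y=\prod_iM_i^p$, Itô's formula gives
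$$dY=pY\sum_i\alpha_i\cdot dW+\frac p2\,Y\Big(p\Big\|\sum_i\alpha_i\Big\|^2-\sum_i\|\alpha_i\|^2\Big)dt .$$
By (1) with $\mu_i=s_i\alpha_i$, the drift is nonnegative. Hence $\mathbb EY_1\ge Y_0$, that is,
$$\mathbb E\prod_iF_i(X)^p\ge\prod_i\big(\mathbb EF_i(X)\big)^p.\tag{2}$$
If (1) is reversed, so is (2).

Next let $G_i:C(D_i)\to[0,1]$ be Lipschitz and monotone in the direction $s_i$. Let $f_\delta$ be the bilinear interpolation of $f$ from $\delta\mathbb Z^2$, with $\delta<1/2$. Then $G_i(f_\delta)$ is a Lipschitz monotone function of finitely many values of $f$ in $D_i^+$. Mollifying it and adding $\varepsilon$ gives a function $F_i$ as above. Since $f_\delta\to f$ uniformly on $D_i$, bounded convergence extends (2), or its reverse, to the variables $G_i(f)$.

Finally, view $A_i$ as a subset of $C(D_i)$. Take
$$G_i(u)=(1-N\operatorname{dist}(u,A_i))_+\quad\text{or}\quad G_i(u)=\min(1,N\operatorname{dist}(u,A_i^c)),$$
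according as $A_i$ is closed or open. These functions are Lipschitz and monotone in the direction $s_i$. They converge pointwise to $\mathbf 1_{A_i}$ as $N\to\infty$, and bounded convergence finishes the proof. ∎

**Lemma 5.** *(a) If $k$ is tame, there is $C$ such that $|k[\mu,\nu]|\le C|\mu|_2|\nu|_2$ for all positive $\mu,\nu$.*

*(b) Under (A), the Cameron–Martin space of $f$ contains an even Schwartz function $\varphi>0$ such that, for some $c>0$,*
$$\|\sigma\|^2\ge\varphi[\sigma,\sigma]\ \text{ for all signed }\sigma,\qquad \varphi[\mu,\mu]\ge c|\mu|_2^2\ \text{ for all positive }\mu .$$

*Proof.* (a) Suppose $k$ is summable, and let $b(z)=\sup_{z+[-1,1]^2}|k|$. Then $b\in\ell^1(\mathbb Z^2)$, and Young's inequality gives
$$|k[\mu,\nu]|\le\sum_{z,w}b(z-w)\mu(Q_z)\nu(Q_w)\le\|b\|_{\ell^1}|\mu|_2|\nu|_2.\tag{3}$$

Suppose instead that $k(x)=\int e^{i\xi\cdot x}g(\xi)\,d\xi$ with $g$ summable. For every $z\in\mathbb Z^2$,
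$$\int_{Q_z}|\hat\mu|^2\le e\int e^{-|\xi-z|^2/2}|\hat\mu(\xi)|^2d\xi=2\pi e\iint e^{iz\cdot(x-y)}e^{-|x-y|^2/2}\,d\mu(x)\,d\mu(y).$$
By (3), this is at most $C|\mu|_2^2$, with $C$ independent of $z$. Now $k[\mu,\nu]=\int\hat\mu\,\overline{\hat\nu}\,g$. Apply Cauchy–Schwarz on each $Q_z$ and sum over $z$.

(b) Let $v\ge0$ be a nonzero smooth even function supported very near $0$. Put $g(\xi)=\varepsilon\,(v*v)(\xi)e^{-|\xi|^2}$. By (A), $0\le g\,d\xi\le d\rho$ when $\varepsilon>0$ is small. Let $\varphi(x)=\int e^{i\xi\cdot x}g(\xi)\,d\xi$.

This even Schwartz function is a positive multiple of the convolution of $\hat v^{\,2}$ with a Gaussian, so it is strictly positive. It lies in the Cameron–Martin space because $g\,d\xi$ has a bounded density with respect to $\rho$. Moreover,
$$\|\sigma\|^2=\int|\hat\sigma|^2d\rho\ge\int|\hat\sigma|^2g\,d\xi=\varphi[\sigma,\sigma].$$
For positive $\mu$, keeping only pairs $x,y$ in the same square $Q_z$ gives $\varphi[\mu,\mu]\ge(\min_{[-1,1]^2}\varphi)\,|\mu|_2^2$. ∎

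**Proof of Theorem 3.** Let $\mu_1,\dots,\mu_m$ be positive measures with sum $\mu$. Positivity and $\kappa-k\ge0$ give
$$\sum_i|\mu_i|_2^2\le|\mu|_2^2,\qquad \sum_i(\kappa-k)[\mu_i,\mu_i]\le(\kappa-k)[\mu,\mu].$$
By Lemma 5,
$$\sum_i\|\mu_i\|^2\le\|\mu\|^2-k[\mu,\mu]+\sum_ik[\mu_i,\mu_i]\le\|\mu\|^2+2C|\mu|_2^2\le\Big(1+\frac{2C}{c}\Big)\|\mu\|^2 .$$
Apply Lemma 4 with $p=1+2C/c$. ∎

The same method gives a substitute for independence.

**Proposition 6.** *Assume (A) and (B′). There are $L,q\ge1$ with the following properties.*

*(a) If $A_1,\dots,A_m$ are increasing events on sets at mutual distance at least $L$, then $\mathbb P(\bigcap A_i)\le\prod\mathbb P(A_i)^{1/q}$.*

*(b) If $A$ is increasing and $A'$ is decreasing, on sets at distance at least $L$, then $\mathbb P(A\cap A')\ge(\mathbb P(A)\mathbb P(A'))^q$.*

*Proof.* (a) If $L\ge4$, no square $Q_z$ meets two of the sets $D_i^+$. For positive measures $\mu_i$ on $D_i^+$, Lemma 5 gives
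$$\Big\|\sum_i\mu_i\Big\|^2\le C\Big|\sum_i\mu_i\Big|_2^2=C\sum_i|\mu_i|_2^2\le\frac Cc\sum_i\|\mu_i\|^2 .$$
This is the reverse of (1) with exponent $1/q$, for any $q\ge C/c$.

(b) Let $\mu,\nu$ be positive, with supports at distance at least $L-2$. Applying (3) to $\varphi\mathbf 1_{\{|x|\ge L-2\}}$ gives $\varphi[\mu,\nu]\le\varepsilon_L|\mu|_2|\nu|_2$, where $\varepsilon_L\to0$ as $L\to\infty$. Choose $L$ with $\varepsilon_L\le c/2$. Then
$$\|\mu-\nu\|^2\ge\varphi[\mu,\mu]+\varphi[\nu,\nu]-2\varphi[\mu,\nu]\ge\frac c2\big(|\mu|_2^2+|\nu|_2^2\big)\ge\frac c{2C}\big(\|\mu\|^2+\|\nu\|^2\big).$$
This is (1) with any exponent $q\ge2C/c$. ∎

## 3. Proof of Theorem 1

We use the following result.

**Theorem (Severo [S, Theorem 1.1 and Corollary 1.2]).** *Let $f$ be a centred stationary ergodic Gaussian field with $\kappa\in C^8$. Suppose that $(f(0),\nabla f(0))$ is non-degenerate and that (A) holds. Then almost surely each of $\{f\ge0\}$ and $\{f=0\}$ has at most one unbounded component.*

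Non-degeneracy follows from (A), because $af(0)+b\cdot\nabla f(0)$ has variance $\int|a+ib\cdot\xi|^2d\rho$.

The field is almost surely $C^3$, and $0$ is almost surely a regular value by Bulinskaya's lemma [AW, Chapter 6]. So each nodal line is a Jordan curve or a properly embedded line, and each compact set meets finitely many nodal lines. Also, the components of $\{f\ge0\}$ are the closures of the components of $\{f>0\}$.

Suppose that Theorem 1 fails. By ergodicity and the symmetry $f\mapsto-f$, almost surely $\{f>0\}$ has an unbounded component $U$ and $\{f<0\}$ has an unbounded component $V$. Both are unique by Severo's theorem.

By (T1), some nodal line $\Gamma$ separates $U$ from $V$. It cannot be a Jordan curve, since both sets are unbounded. So $\Gamma$ is the unique unbounded nodal line.

**Step 1: uniqueness survives the removal of a disc.** *Almost surely, for each $r$ there is $R\ge r$ such that any two points of $U\setminus B_R$ are joined by a path in $\{f>0\}\setminus B_r$.*

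Let $K$ be the union of $B_r$ and the bounded nodal lines that meet it. This set is compact. Let $\Omega$ be the component of $\mathbb R^2\setminus\Gamma$ containing $U$. By the Schoenflies theorem, $\overline\Omega\cup\{\infty\}$ is a closed topological disc with $\infty$ on its boundary. Hence there is $R\ge r$ such that any two points of $\Omega\setminus B_R$ are joined by a path in $\Omega\setminus K$.

Let $x,y\in U\setminus B_R$, and put $Z=\{f=0\}\cup B_r$. Each component of $Z$ is a nodal line or a subset of $K\cup\Gamma$. No nodal line separates $x$ from $y$, because both lie in $U$. No subset of $K\cup\Gamma$ separates them, by the choice of $R$. By (T1), they lie in the same component of the open set $\mathbb R^2\setminus Z$. On that component $f>0$, which proves the claim.

**Step 2: recurrence along a line gives an arch.** A similar step appears in [KK]. Since $U$ is open and nonempty, stationarity gives $\theta:=\mathbb P(0\in U)>0$. Let $e_1=(1,0)$ and
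$$a_n=\mathbb P(ne_1\in U,\ -ne_1\in U)=\mathbb P(0\in U,\ 2ne_1\in U).$$
By Jensen's inequality,
$$\theta^2\le\mathbb E\Big(\frac1N\sum_{j=1}^N\mathbf 1_{\{2je_1\in U\}}\Big)^2=\frac1{N^2}\sum_{i,j=1}^Na_{|i-j|}.$$
Therefore $\limsup_n a_n\ge\theta^2$.

Fix $r>0$. By Step 1, the probability that $ne_1$ and $-ne_1$ both lie in $U$ but are not joined in $\{f>0\}\setminus B_r$ tends to $0$. So for some $x=ne_1$, the points $x$ and $-x$ are joined in $\{f>0\}\setminus B_r$ with probability at least $\theta^2/2$. Choose a compact annulus $D$, centred at $0$ and disjoint from $B_r$, such that they are joined in $\{f>0\}\cap D$ with probability at least $\theta^2/4$.

**Step 3: two arches block $V$.** Along a path in $D$ from $x$ to $-x$, the argument changes by an odd multiple of $\pi$. Let $A_+$ be the event that $\{f>0\}\cap D$ contains such a path with positive change. Define $A_-$ likewise with negative change. Both events are increasing, and $\mathbb P(A_+\cup A_-)\ge\theta^2/4$.

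Since $\kappa$ is even, $f(-\,\cdot)$ has the same law as $f$. Applying $y\mapsto-y$ to a path from $x$ to $-x$, and then reversing its direction, gives a path from $x$ to $-x$ with the opposite change of argument. Hence $\mathbb P(A_+)=\mathbb P(A_-)\ge\theta^2/8$. By Theorem 3,
$$\mathbb P(A_+\cap A_-)\ge(\theta^2/8)^{2p}.$$

On $A_+\cap A_-$, follow the first path and return along the second. This gives a loop in $\{f>0\}\setminus B_r$ with nonzero winding number about every point of $B_r$. The set $V$ is connected, unbounded and disjoint from the loop, so the winding number vanishes on $V$. Thus
$$\mathbb P(V\cap B_r=\emptyset)\ge(\theta^2/8)^{2p}\qquad\text{for every }r>0 .$$
The left side tends to $0$ as $r\to\infty$, since $V$ is almost surely nonempty. This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

In this section $f$ is $D_4$-symmetric and need only be continuous. Paths need not be simple, so the union of two intersecting paths is a path. A path is *positive* if $f>0$ on it. Its *width* and *height* are the lengths of its projections on the two axes.

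Let $h(a,b)$ be the probability of a positive left–right crossing of $[0,a]\times[0,b]$. It is nonincreasing in $a$ and nondecreasing in $b$.

### 4.1 Preliminary estimates

**Lemma 7.** *For every $n>0$, $h(n,n)\ge1/2$.*

*Proof.* Let $\varphi$ be as in Lemma 5. Suppose that $[0,n]^2$ has no positive left–right crossing. By (T2), a connected subset of $\{f\le0\}$ joins its top and bottom. So for each $\varepsilon>0$ the open set $\{f-\varepsilon\varphi<0\}$ contains a top–bottom crossing.

By the Cameron–Martin theorem, the law of $f-\varepsilon\varphi$ tends to that of $f$ in total variation as $\varepsilon\to0$. The sign and rotation symmetries now give $1-h(n,n)\le h(n,n)$. ∎

**Lemma 8.** *For $\delta>0$ and $K>1$ there is $C$ such that $h(Ks,s)\ge h((1+\delta)s,s)^C$ for all $s>0$.*

*Proof.* Require positive left–right crossings of the rectangles $[j\delta s,(j+1)\delta s+s]\times[0,s]$ for $0\le j\le\lceil K/\delta\rceil$. Require also positive top–bottom crossings of the squares in which consecutive rectangles overlap. Each of these events has probability at least $h((1+\delta)s,s)$. Together they give a crossing of $[0,Ks]\times[0,s]$. Apply Theorem 3. ∎

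Put $\lambda(n)=h(4n,2n)$. Call a path *$n$-long* if, for some $s\in[n/2,3n/2]$, one of its width and height is at most $s$ and the other is at least $1.1s$.

**Lemma 9.** *For each $\varepsilon>0$ there is $\eta\in(0,1/2)$ with the following property. If $\lambda(n)<\eta$, then any given axis-parallel square of side $10n$ contains a positive $n$-long path with probability at most $\varepsilon$.*

*Proof.* An $n$-long path contains a lengthwise crossing of a rectangle with corners in $(n/100)\mathbb Z^2$, short side $t\in[s,s+0.02n]$ and long side at least $1.1s-0.02n$. Since $s\in[n/2,3n/2]$, the long side is at least $1.01t$, and $t\in[n/2,2n]$.

The number of such rectangles arising from paths in the given square is bounded by an absolute constant. By monotonicity and Lemma 8,
$$\lambda(n)\ge h(8t,t)\ge h(1.01t,t)^C.$$
So each rectangle has a positive lengthwise crossing with probability at most $\lambda(n)^{1/C}$. A union bound finishes the proof. ∎

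With $p$ as in Theorem 3, fix
$$c_1=\frac1{1600},\qquad c_2=\frac{c_1}2,\qquad \varepsilon=\frac12c_2^{3p}.$$
Take $\eta$ from Lemma 9. Call the scale $n$ *bad* if $\lambda(n)<\eta$.

### 4.2 Passing through bad scales

Define the rectangles
$$T(n,y)=[-0.6n,0.6n]\times[y,y+n],\qquad S(n,y)=[-0.8n,0.8n]\times[y,y+n].$$
A path *blocks* a rectangle if it meets every left–right crossing of that rectangle, positive or not. In particular, a path that contains a top–bottom crossing blocks the rectangle.

For $m\le n$ and $y\in[0,n-m]$, let $\mathcal L(n,m,y)$ be the following increasing event: some positive path in $S(n,0)$ meets the left side of $S(n,0)$ and blocks $T(m,y)$.

**Lemma 10.** *Let $n$ be bad. There is $y\in[0,9n]$ such that, with probability at least $c_1$, some positive path in $S(10n,0)$ meets the left side and contains a top–bottom crossing of $T(n,y)$. In particular, $\mathbb P(\mathcal L(10n,n,y))\ge c_1$.*

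*Proof.* By Lemmas 7 and 9, with probability at least $1/4$ the square $[0,10n]^2$ has a positive left–right crossing $\gamma$ and contains no positive $n$-long path. Work on this event.

Let $\gamma'$ be the part of $\gamma$ after its last visit to the line $\{x_1=8n\}$. It has width $2n$ and is not $n$-long, so its height exceeds $1.5n$. Hence a subpath $\gamma''$ of $\gamma'$ lies in a strip $\mathbb R\times[y,y+n]$ and joins its two sides, for some $y\in(n/2)\mathbb Z\cap[0,9n]$.

The path $\gamma''$ has height $n$, so its width is less than $1.1n$. It is therefore a top–bottom crossing of $[b,b+1.2n]\times[y,y+n]$ for some $b\in(n/10)\mathbb Z\cap[8n,10n]$.

There are $21\cdot19<400$ pairs $(b,y)$. So for one fixed pair, such paths exist with probability at least $c_1$. Translate horizontally by $-(b+0.6n)$. The small rectangle becomes $T(n,y)$. The path $\gamma$ now starts in $\{x_1\le-8.6n\}$ and stays in $\{x_1\le1.4n\}$, while $\gamma'$ lies in $\{x_1\ge-2.6n\}$. The part of $\gamma$ after its last visit to $\{x_1=-8n\}$ is the required path. ∎

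The next lemma moves up one scale with no loss in the constant.

**Lemma 11.** *Let $n$ be bad and $m\le n$. If $\mathbb P(\mathcal L(n,m,y))\ge c_2$ for some $y\in[0,n-m]$, then $\mathbb P(\mathcal L(10n,m,y''))\ge c_2$ for some $y''\in[0,10n-m]$.*

*Proof.* Let $y'$ be the height given by Lemma 10, and put $y''=y'+y$. Let $E$ be the increasing event that some positive top–bottom crossing of $T(n,y')$ fails to block $T(m,y'')$.

Outside $E$, the event of Lemma 10 implies $\mathcal L(10n,m,y'')$. So if $\mathbb P(E)\le c_2$, the latter event has probability at least $c_1-c_2=c_2$, as required.

Suppose instead that $\mathbb P(E)>c_2$. Let $\mathcal L'$ be the translate of $\mathcal L(n,m,y)$ by $(0,y')$, and let $\mathcal R'$ be its mirror image in the vertical axis. By Theorem 3,
$$\mathbb P(E\cap\mathcal L'\cap\mathcal R')\ge c_2^{3p}>\varepsilon .$$
On this event there exist:

- a positive top–bottom crossing $\pi$ of $T(n,y')$;
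- a left–right crossing $\beta$ of $T(m,y'')$ that is disjoint from $\pi$;
- positive paths $\gamma_L,\gamma_R$ in $S(n,y')$ that meet its left and right sides respectively, and that both meet $\beta$.

The union $\gamma_L\cup\beta\cup\gamma_R$ joins the left and right sides of $S(n,y')$ inside that rectangle. By (T2), $\pi$ meets $\gamma_L$ or $\gamma_R$. The two cases are symmetric, so suppose it meets $\gamma_L$.

If $\pi$ has width at most $n/1.1$, then it is $n$-long. Otherwise, since $\pi\subset\{x_1\ge-0.6n\}$, it reaches $\{x_1>0.3n\}$. Then $\pi\cup\gamma_L$ has height $n$ and width greater than $1.1n$, so it is $n$-long.

Thus $S(n,y')$ contains a positive $n$-long path with probability greater than $\varepsilon$. This contradicts Lemma 9, because $n$ is bad. ∎

### 4.3 Conclusion

**Proof of (i).** Fix $N>0$ and put $n_j=10^{-j}N$. By continuity of $f$, $\liminf_{n\to0}\lambda(n)\ge\mathbb P(f(0)>0)=1/2$. So sufficiently small scales are not bad.

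Let $J\ge1$ be the smallest positive index for which $n_J$ is not bad, and put $m=n_{J-1}=10n_J$. By Lemma 8,
$$h(1.6m,m)\ge h(16n_J,2n_J)\ge\lambda(n_J)^C\ge\eta^C=:c_3,$$
where $c_3>0$ does not depend on $N$. If $J=1$, this says that $h(1.6N,N)\ge c_3$.

If $J\ge2$, the scales $n_1,\dots,n_{J-1}$ are bad. Apply Lemma 10 at scale $m$, and then Lemma 11 successively at the scales $n_{J-2},\dots,n_1$ (none if $J=2$). This gives $y\in[0,N-m]$ with $\mathbb P(\mathcal L(N,m,y))\ge c_2$.

Intersect this event with its mirror image, and with the event that $T(m,y)$ has a positive left–right crossing. The last event has probability at least $c_3$. That crossing meets both blocking paths, so $S(N,0)$ has a positive left–right crossing. By Theorem 3,
$$h(1.6N,N)\ge(c_2^2c_3)^p .$$

In both cases the bound is independent of $N$. Lemma 8 and monotonicity now give $\inf_nh(an,n)>0$ for every $a>0$.

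A negative top–bottom crossing excludes a positive left–right crossing. Hence $h(an,n)\le1-h(n,an)$, which gives the upper bound. ∎

**Proof of (ii).** Let $n\ge3L$. By (i) and Proposition 6(b), with probability bounded below there is both a positive left–right crossing of $[0,an]\times[0,n/3]$ and a negative left–right crossing of $[0,an]\times[2n/3,n]$. Every top–bottom crossing of the whole rectangle then meets both, and so meets $\{f=0\}$. Apply (T2). ∎

**Proof of (iii).** The square annulus $[-2s,2s]^2\setminus(-s,s)^2$ is the union of four rectangles of size $4s\times s$. Let $E_s$ be the event that all four have negative lengthwise crossings. By (i) and Theorem 3 applied to $-f$, we have $\mathbb P(E_s)\ge c>0$ for all $s$. The complement $E_s^c$ is a closed increasing event on the annulus.

Take $s_j=4^jLr$ for $j\ge0$. The corresponding annuli are at mutual distance at least $L$. If a component of $\{f\ge0\}$ meets both $B_r$ and $\mathbb R^2\setminus B_R$, then $E_{s_j}$ fails whenever $3s_j\le R$. The number $M$ of such indices is at least $\log_4(R/(3Lr))$. By Proposition 6(a), the probability is at most $(1-c)^{M/q}\le C(r/R)^\alpha$. ∎

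**Remark.** The bound $\mathbb P(E_s)\ge c$ uses only (A), (B) and $D_4$-symmetry. It implies that, with positive probability, $E_s$ occurs for arbitrarily large integers $s$. On that event $\{f\ge0\}$ has no unbounded component. So for ergodic $D_4$-symmetric fields, Theorem 1 holds without any smoothness assumption. In particular, the conjecture of [MRV], under exactly its stated hypotheses, is true for every field that satisfies (A) and (B).

## References

[A] K. S. Alexander, *Boundedness of level lines for two-dimensional random fields*, Ann. Probab. 24 (1996).

[AW] J.-M. Azaïs and M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

[BG1] V. Beffara and D. Gayet, *Percolation of random nodal lines*, Publ. Math. IHÉS 126 (2017).

[BG2] V. Beffara and D. Gayet, *Percolation without FKG*, arXiv:1710.10644, revised version.

[BMW] D. Beliaev, S. Muirhead and I. Wigman, *Russo–Seymour–Welsh estimates for the Kostlan ensemble of random polynomials*, Ann. Inst. H. Poincaré Probab. Statist. 57 (2021).

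[Bo] C. Borell, *Positivity improving operators and hypercontractivity*, Math. Z. 180 (1982).

[BR1] B. Bollobás and O. Riordan, *The critical probability for random Voronoi percolation in the plane is 1/2*, Probab. Theory Related Fields 136 (2006).

[BR2] B. Bollobás and O. Riordan, *Percolation on self-dual polygon configurations*, in *An Irregular Mind*, Springer, 2010.

[CDP] W.-K. Chen, N. Dafnis and G. Paouris, *Improved Hölder and reverse Hölder inequalities for Gaussian random vectors*, Adv. Math. 280 (2015).

[GKR] A. Gandolfi, M. Keane and L. Russo, *On the uniqueness of the infinite occupied cluster in dependent two-dimensional site percolation*, Ann. Probab. 16 (1988).

[KK] F. R. Klausen and N. Kravitz, *Half-plane non-coexistence without FKG*, arXiv:2602.12261.

[KT] L. Köhler-Schindler and V. Tassion, *Crossing probabilities for planar percolation*, Duke Math. J. 172 (2023).

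[M] S. Muirhead, *Boundedness of the nodal domains of additive Gaussian fields*, Theory Probab. Math. Statist. 106 (2022).

[MRV] S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. Köhler-Schindler, *The phase transition for planar Gaussian percolation models without FKG*, Ann. Probab. 51 (2023); arXiv:2010.11770.

[MV] S. Muirhead and H. Vanneuville, *The sharp phase transition for level set percolation of smooth planar Gaussian fields*, Ann. Inst. H. Poincaré Probab. Statist. 56 (2020).

[N] M. H. A. Newman, *Elements of the Topology of Plane Sets of Points*, 2nd ed., Cambridge University Press, 1951.

[P] L. D. Pitt, *Positively correlated normal variables are associated*, Ann. Probab. 10 (1982).

[RV] A. Rivera and H. Vanneuville, *Quasi-independence for nodal lines*, Ann. Inst. H. Poincaré Probab. Statist. 55 (2019).

[S] F. Severo, *Uniqueness of unbounded component for level sets of smooth Gaussian fields*, Int. Math. Res. Not.; arXiv:2208.04340.

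[SW] P. Sarnak and I. Wigman, *Topologies of nodal sets of random band-limited functions*, Comm. Pure Appl. Math. 72 (2019).
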